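# On 2-Query Locally Testable Codes Approaching The Singleton Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best trade-off between rate and distance for 2-query locally testable codes (LTCs) over large constant alphabets. For every $\delta\in(0,1)$ and $\varepsilon>0$, we construct 2-query LTCs of relative distance $\delta$ and rate $1-\delta-\varepsilon$, which matches the Singleton bound. The good 2-query LTCs known so far have rate at most $\frac12$.

Codes with these parameters cannot be additive, so they cannot be cocycle codes of sheaves. We settle the additive case as well, for every number of queries $t\ge2$: the optimal rate is $1-\delta/(1-(1-\delta)^t)$. In particular, the optimal rate of a locally testable $0$-cocycle code is $(1-\delta)/(2-\delta)$. All constructions are explicit and unconditional.

## 1 Introduction

**Locally Testable Codes.** A code $C\subseteq\Sigma^n$ is locally testable if a randomized procedure reading a bounded number of letters accepts all codewords, and rejects other words with probability at least proportional to their distance from $C$. A family of codes is *good* if its rate and relative distance are bounded away from $0$. By the Singleton bound, a code of relative distance $\delta$ has rate at most $1-\delta+\frac1n$.

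**2-Query LTCs.** Two is the least number of queries for which a good LTC can exist. Ben-Sasson, Goldreich and Sudan [BGS] showed that a good 2-query LTC is neither binary nor a linear code whose alphabet is the ground field. First and Kaufman [FK22] proposed to obtain such codes from sheaves. Their tower paradigm [FK22, Theorem 11.1] produces good 2-query LTCs from one sheaved complex satisfying three conditions. They left the existence of that complex open.

**Earlier Constructions.** Good LTCs with a large number of queries were found by Dinur, Evra, Livne, Lubotzky and Mozes [DELLM] and by Panteleev and Kalachev [PK]. Applying the distance amplification of [KMRS] to the codes of [DELLM] brings them within $\varepsilon$ of the Singleton bound, but the number of queries grows as $\varepsilon\to0$.

Good 2-query LTCs were then constructed by First and Kaufman [FK24] from sheaves on square complexes. First and Lazarovici [FL] transferred them by concatenation to every alphabet with at least three letters. All these 2-query codes have rate at most $\frac12$ (see Proposition 7.1). More recent work concerns other features of LTCs, such as quantum testability [GJ], multiplication [Li] and testing at small acceptance probability [DOV].

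### 1.1 Main Contributions

**Two Queries Suffice for The Singleton Bound.** Every pair of rate and relative distance strictly below the Singleton bound is attained by 2-query LTCs (Theorem 2.1). We know of no earlier good 2-query LTC of rate above $\frac12$. Nor do we know of earlier LTCs that approach the Singleton bound with any fixed number of queries.

**The Exact Trade-Off for Additive Codes.** For each $t\ge 2$ and $\delta$, we find the best rate of an additive $t$-query LTC (Theorem 2.2). The case $t=2$ gives $0$-cocycle codes, as in the conclusion of the tower paradigm, with no hypothesis and with optimal rate.

**The Cost in Alphabet Size and Soundness.** Our 2-query codes within $\varepsilon$ of the Singleton bound have soundness $\varepsilon^{O(1)}$ and need $\exp(\varepsilon^{-O(1)})$ letters. At rate $1-\varepsilon$, both bounds are optimal up to the exponents (Theorem 2.3).

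Our codes are built on square complexes. We do not decide whether initial data for the tower paradigm exists [FK22, Question 11.3].

### 1.2 Conceptual and Methodological Contributions

**Testing Several Codewords Through Their Sum.** A Tanner code on a bipartite graph can be checked with two queries if every symbol is stored at both ends of its edge. We take $t-1$ collections of Tanner codewords and store only their sum at the right ends. The symbols are arranged so that the unwanted summands can be cancelled with one query each. The distance analysis extends that of Alon, Edmonds and Luby [AEL]. The cancellation and the resulting rate formula resemble those in private information retrieval [SJ].

**Replacing The Second Copy by Inner Products.** Storing symbols twice limits the rate to $\frac12$. However, integer vectors sum to zero exactly when the entries of their Gram matrix do. Each entry is short and involves only two vectors, so a Gram matrix can replace the second copy. This device goes back to Behrend [Beh] and Ruzsa–Szemerédi [RS], and we use the form given to it by Abboud, Lewi and Williams [ALW]. Its application to LTCs appears to be new.

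## 2 Overview of The Main Results

The terminology is recalled in §3.1.

### 2.1 General Codes

**Theorem 2.1.** *There is a constant $\nu$ with the following property. Let $\delta\in(0,1)$, let $\varepsilon\in(0,\frac12]$, and let $\Sigma$ be any alphabet with $\log|\Sigma|\ge\varepsilon^{-\nu}$. Then there is an explicit infinite family of codes over $\Sigma$ with relative distance at least $\delta$, rate at least $1-\delta-\varepsilon$, and a 2-query tester of soundness at least $\varepsilon^{\nu}$.*

### 2.2 Additive Codes and Sheaves

For $t\ge2$ and $\rho=1-\delta$, put
$$R_t(\delta)=1-\frac{\delta}{1-(1-\delta)^t}=\frac{\rho+\dots+\rho^{t-1}}{1+\rho+\dots+\rho^{t-1}}.$$
Thus $R_2(\delta)=\frac{1-\delta}{2-\delta}$, and $R_t(\delta)\to1-\frac1t$ as $\delta\to0$.

**Theorem 2.2.** *For every $t\ge2$ there is $\nu=\nu(t)$ such that the following hold for all $\delta\in(0,1)$.*

*(i) For every finite field $\mathbb F$ and $\varepsilon\in(0,\frac12]$, there is an explicit infinite family of $\mathbb F$-codes with relative distance at least $\delta$, rate at least $R_t(\delta)-\varepsilon$, and a $t$-query tester of soundness at least $\varepsilon^\nu$. The alphabet has dimension at most $\varepsilon^{-\nu}$. For $t=2$, these are $0$-cocycle codes of sheaves on graphs of bounded degree, and the natural tester has the stated soundness.*

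*(ii) A group code of length $n$ and relative distance at least $\delta$ that has a $t$-query tester of positive soundness has rate at most $R_t(\delta)+O_{t,\delta}(1/n)$.*

Part (ii) adapts a count that is standard for LDPC codes on the erasure channel; compare [SU]. The new statement is that LTCs attain this bound. The codes of both theorems can also be decoded from a constant fraction of errors in linear time (Corollary 6.3).

### 2.3 Alphabet Size and Soundness

**Theorem 2.3.** *Let $C\subseteq\Sigma^n$ have rate $r$, minimum distance $d\ge2$, and a 2-query tester of soundness $\mu>0$. Then*
$$\text{(i)}\quad r\le\frac{n-d+1}{n}-\frac{(1-d/n)^2}{4\log|\Sigma|},\qquad\qquad\text{(ii)}\quad \mu\le 8(1-r).$$

By (i), a family with the rate and distance of Theorem 2.1 must have $\log|\Sigma|\ge(1-\delta)^2/(4\varepsilon)$.

### 2.4 Organization of The Paper

Chapter I fixes notation and constructs locally testable Tanner codes whose constants do not depend on the field. Chapter II proves Theorem 2.2(i) and then Theorem 2.1. Chapter III proves the upper bounds. Apart from textbook facts, the only result we quote is Theorem 3.1.

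# Chapter I. Foundations

## 3 Preliminaries

### 3.1 Conventions

Logarithms are natural, and $[m]=\{1,\dots,m\}$. The rate of $C\subseteq\Sigma^n$ is $\log|C|/(n\log|\Sigma|)$. We write $\operatorname{dist}$ for the normalized Hamming distance. A code with one word has relative distance $1$.

A *$t$-query tester of soundness $\mu$* reads at most $t$ letters, chosen randomly and non-adaptively. It always accepts codewords, and it rejects each word $w$ with probability at least $\mu\operatorname{dist}(w,C)$. A family is *explicit* if, for fixed parameters, its tests can be listed in time polynomial in the block length.

We call $C$ a *group code* if $\Sigma$ is a group and $C$ is a subgroup of $\Sigma^n$. We call it an *$\mathbb F$-code*, or *additive*, if $\Sigma$ is an $\mathbb F$-vector space and $C$ is a subspace.

A *sheaf* $\mathcal F$ on a graph assigns vector spaces to vertices and edges, and a linear restriction map $\mathcal F(v)\to\mathcal F(e)$ to each incidence $v\in e$. Suppose that $\mathcal F(v)=\Sigma$ for all $v$. The *$0$-cocycle code* consists of the words whose two restrictions agree on every edge. Its *natural tester* checks a uniformly random edge.

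### 3.2 Expanders

**Theorem 3.1** ([LPS]). *For every sufficiently large prime $q\equiv1\pmod{20}$, the group $G=\mathrm{PSL}_2(\mathbb F_q)$ has an explicit symmetric set of six generators such that the normalized adjacency operator of the Cayley graph has norm at most $\sqrt5/3$ on functions of mean zero.*

**Notation 3.2.** Given $\eta\in(0,\frac14)$, put
$$\gamma=10^{-6}\eta^2,\qquad K=8/\gamma^2,\qquad \lambda=1/(4K).$$
Let $D=6^{m_0}$ be the least power of $6$ with $D^{-1/7}\le\lambda$, and put
$$\Delta=D^2,\qquad K_1=48K\Delta .$$
Then $D\ge1/\eta$, and $K,D,\Delta,K_1$ are bounded by polynomials in $1/\eta$.

Let $G$ be as in Theorem 3.1 and let $N=|G|$. Let $a_1,\dots,a_D$ list all products of $m_0$ generators, with multiplicity. This list is invariant under inversion. Define operators on real functions on $G$ by
$$(A_Lf)(g)=\mathbb E_i\,f(a_ig),\qquad (A_Rf)(g)=\mathbb E_j\,f(ga_j),\qquad A=A_LA_R .$$
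All three are self-adjoint. Since $\sqrt5/3<6^{-1/7}$, they have norm at most $\lambda$ on functions of mean zero.

We identify $[\Delta]$ with $[D]^2$. For $b=(i,j)\in[\Delta]$, let $\pi_b(g)=a_iga_j$. Then
$$(Af)(g)=\mathbb E_b\,f(\pi_bg)=\mathbb E_b\,f(\pi_b^{-1}g).$$

## 4 Locally Testable Tanner Codes over Any Field

Let $\mathbb F$ be a finite field. For $x\in\mathbb F^{G\times[\Delta]}$, the *left view* at $g\in G$ is the vector $b\mapsto x(g,b)$. The *right view* at $h\in G$ is the vector $b\mapsto x(\pi_b^{-1}h,b)$.

**Theorem 4.1.** *With Notation 3.2, there is a subspace $B\subseteq\mathbb F^\Delta$, independent of $G$, such that the space $T$ of words having all left and right views in $B$ satisfies:*

*(i) $\dim T\ge(1-4\eta)\Delta N$.*

*(ii) Every nonzero $x\in T$ has at least $\gamma^2N/4$ nonzero left views.*

*(iii) If at most $\beta$ of the left and right views of a word $x$ lie outside $B$, then some $x'\in T$ differs from $x$ in at most $K_1\beta$ left views.*

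This is a variant of the main result of [DELLM], viewed as a Tanner code as in [LZ], and we claim no novelty for it. We include a proof because Section 6 needs constants that are independent of $\mathbb F$.

### 4.1 The Local Code

**Lemma 4.2.** *There is a $0$-$1$ matrix $H$ with $D$ columns, at most $\eta D$ rows, and at most $8$ ones in each column, with the following property. For every set $U$ of at most $\gamma D$ columns, at least $4|U|$ rows have exactly one $1$ in $U$.*

*Proof.* Take $\lfloor\eta D\rfloor\ge\eta D/2$ rows. For each column, draw $8$ rows independently and uniformly, and put ones there. Let $|U|=u$. If the $8u$ draws for $U$ take at least $6u$ values, then at least $4u$ values are drawn exactly once, as required. Otherwise at least $2u$ draws repeat an earlier value. The probability that this happens for some $U$ is at most
$$\sum_{1\le u\le\gamma D}\binom Du\binom{8u}{2u}\Big(\frac{16u}{\eta D}\Big)^{2u}\le\sum_{1\le u\le\gamma D}\Big(\frac{4096e^3u}{\eta^2D}\Big)^u\le\sum_{u\ge1}10^{-u}<1.\qquad\square$$

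Let $C_0=\ker H\subseteq\mathbb F^D$. Its dimension is at least $(1-\eta)D$, and its nonzero words have weight greater than $\gamma D$. Let $B=C_0\otimes C_0$ be the space of $D\times D$ matrices with all rows and columns in $C_0$. Then $\dim B\ge(1-2\eta)\Delta$.

The next lemma follows Dinur, Sudan and Wigderson [DSW]. We write $|E|$ for the number of nonzero entries of a matrix $E$.

**Lemma 4.3.** *Let $P,Q\in\mathbb F^{D\times D}$, and suppose that the rows of $P$ and the columns of $Q$ lie in $C_0$. Then there is $W\in B$ with*
$$\#\{\text{rows in which }W\ne P\}+\#\{\text{columns in which }W\ne Q\}\le K|P-Q|/D .$$

*Proof.* Put $E=P-Q$ and $\tau=2|E|/(\gamma D)$. If $\tau\ge\gamma D/2$, then $K|E|/D\ge2D$ and $W=0$ works. Assume that $\tau<\gamma D/2$.

Call a row $h$ of $H$ *bad* if $Eh^\top\neq0$. Since $Eh^\top=-Qh^\top\in C_0$, each bad row gives more than $\gamma D$ nonzero entries of $EH^\top$. As $|EH^\top|\le8|E|$, there are at most $4\tau$ bad rows.

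Call $U\subseteq[D]$ *closed* if every row of $H$ with exactly one $1$ in $U$ is bad. The support of each row of $E$ is closed, and a union of closed sets is closed. By Lemma 4.2, a closed set of size at most $\gamma D$ has size at most $\tau$.

Let $R$ index the rows of $E$ of weight at most $\gamma D/2$. It omits at most $\tau$ rows. Form the union of the supports of these rows, adding one at a time. By induction, each partial union has size at most $\tau+\gamma D/2\le\gamma D$, and hence at most $\tau$. So $P=Q$ on $R\times R'$ for a set $R'$ that omits at most $\tau$ columns.

The common submatrix lies in $C_0|_R\otimes C_0|_{R'}$, so it extends to some $W\in B$. Words of $C_0$ are determined by their restrictions to $R$, and also by their restrictions to $R'$. Hence $W=P$ in all rows of $R$, and $W=Q$ in all columns of $R'$. Finally, $2\tau\le K|E|/D$. $\square$

### 4.2 Proof of Theorem 4.1

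Part (i) holds because each of the $2N$ views imposes at most $2\eta\Delta$ linear conditions.

For the other parts, consider the multigraph with vertex set $V=G\times\{00,10,01,11\}$ and the following edges:

- *row edges* of label $i$ join $(g,00)$ to $(a_ig,10)$, and $(g,01)$ to $(a_ig,11)$;
- *column edges* of label $j$ join $(g,00)$ to $(ga_j,01)$, and $(g,10)$ to $(ga_j,11)$.

Regard $(g,i,j)\in G\times[\Delta]$ as a square with label $(i,j)$ and corners $(g,00)$, $(a_ig,10)$, $(ga_j,01)$, $(a_iga_j,11)$. Every vertex $v$ lies on exactly one square of each label, so a word $x$ has a view $x_v\in\mathbb F^{D\times D}$. The views of types $00$ and $11$ are the left and right views.

The views at the ends of a row edge of label $i$ share their $i$-th row, and likewise for columns. Conversely, a family of matrices that agrees in this way along all edges is the family of views of a word. Every edge has an end of type $00$ or $11$. Hence a view of type $10$ or $01$ lies in $B$ whenever the views at all its neighbors do.

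**Proof of (ii).** Let $S,S'\subseteq G$ index the nonzero views of types $00$ and $10$. A nonzero matrix in $B$ has more than $\gamma D$ nonzero rows. Therefore $\gamma1_S\le A_L1_{S'}$ and $\gamma1_{S'}\le A_L1_S$ pointwise. With the standard inner product,
$$\gamma^2|S|\le\langle1_S,A_L^21_S\rangle\le|S|\,(|S|/N+\lambda^2).$$
Since $S\ne\emptyset$, we get $|S|/N\ge\gamma^2-\lambda^2\ge\gamma^2/4$.

**Proof of (iii).** At most $(1+2D)\beta\le3D\beta$ vertices $v$ have $x_v\notin B$. Put $z_v=0$ at these vertices and $z_v=x_v$ elsewhere. Call an edge *disputed* if the matrices $z_v$ at its ends differ in the row or column it labels. At most $6\Delta\beta$ edges are disputed.

While possible, replace one $z_v$ by another element of $B$ so as to decrease the number of disputed edges. This stops within $6\Delta\beta$ steps. If no dispute remains, the $z_v$ are the views of some $x'\in T$, and at most $9\Delta\beta\le K_1\beta$ of them differ from the views of $x$.

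Suppose that disputes remain. Let $f(v)$ count the disputed edges at $v$, and let $M$ be the operator averaging over the $2D$ neighbors of a vertex. We claim that
$$f\le2K\cdot Mf\quad\text{pointwise.}\tag{4.1}$$

Fix $v$. Let $u_i$ be its neighbor along the row edge of label $i$, and $u'_j$ its neighbor along the column edge of label $j$. Put $P(i,j)=z_{u_i}(i,j)$ and $Q(i,j)=z_{u'_j}(i,j)$. Since $z_v$ cannot be improved, Lemma 4.3 gives $f(v)\le K|P-Q|/D$.

If $P(i,j)\ne Q(i,j)$, then $u_i$ or $u'_j$ disagrees in entry $(i,j)$ with the fourth corner of their square. So the column edge $j$ at $u_i$ or the row edge $i$ at $u'_j$ is disputed. Thus
$$|P-Q|\le\sum_if(u_i)+\sum_jf(u'_j)=2D\,(Mf)(v),$$
which proves (4.1).

Write $f=f'+f''$, where $f'$ is constant on each of the four copies of $G$ and $f''$ has mean zero on each. The operator $M$ preserves this orthogonal decomposition, and $\|Mf''\|\le\lambda\|f''\|$. By Cauchy–Schwarz, $\|f'\|^2\le\|f\|^2\,|\operatorname{supp}f|/N$. So (4.1) gives
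$$\|f\|^2\le2K\langle f,Mf\rangle\le2K\big(|\operatorname{supp}f|/N+\lambda\big)\|f\|^2 .$$
Hence $|\operatorname{supp}f|\ge N/(4K)$. But $|\operatorname{supp}f|\le12\Delta\beta$, so $N\le K_1\beta$, and we may take $x'=0$. $\square$

# Chapter II. Codes of Optimal Rate

## 5 Additive Codes

We prove Theorem 2.2(i). Fix $t,\delta,\varepsilon$, put $\rho=1-\delta$, and use Notation 3.2 with $\eta=\varepsilon/(8t)$.

### 5.1 The Construction

Let $I=[\Delta]^t$ and $L=|I|$. We write elements of $I$ as $\alpha=(\alpha_0,\dots,\alpha_{t-1})$. An *$i$-line* is a subset of $I$ obtained by fixing all coordinates except $\alpha_i$. We identify it with $[\Delta]$ through $\alpha_i$.

We may assume that $|\mathbb F|\ge L$. Otherwise, pass to an extension of degree at most $\lceil\log_2L\rceil$ and regard the resulting codes as $\mathbb F$-codes.

For each $i\in[t-1]$, choose a union of $i$-lines $J_i\subseteq I$ whose density $\rho_i=|J_i|/L$ satisfies
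$$\rho^i-2\eta\le\rho_i\le\max\{0,\rho^i-\eta\}.\tag{5.1}$$
This is possible because a line has density at most $1/\Delta\le\eta$.

Take a Reed–Solomon code of dimension $|J_i|$ in $\mathbb F^I$. Let $U_i$ consist of those of its words $u$ that satisfy $u|_\ell\in B$ for all $i$-lines $\ell\subseteq J_i$. By polynomial interpolation:

- **(U1)** Restriction gives an isomorphism $U_i\to\prod_{\ell\subseteq J_i}B$.
- **(U2)** A nonzero word of $U_i$ has fewer than $\rho_iL$ zeros.

**Construction 5.1.** The positions are the elements of $G$, and the alphabet is
$$\Sigma_t=\mathbb F^I\times U_1\times\dots\times U_{t-1}.$$
Write the letters of a word $w$ as $w_g=(c_g,u_{1,g},\dots,u_{t-1,g})$. For $h\in G$, define $u_i^h\in\mathbb F^I$ by
$$u_i^h(\alpha)=u_{i,\,\pi_{\alpha_i}^{-1}h}(\alpha).$$
The code $\mathcal C_t\subseteq\Sigma_t^G$ is defined by the following constraints *at $h$*, for all $h\in G$.

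- **(E1)** For each $\alpha\in I$: $\ c_h(\alpha)=\sum_{i=1}^{t-1}u_i^h(\alpha)$.
- **(E2)** For each $i\in[t-1]$ and each $i$-line $\ell\subseteq J_i$: $\ \big(c_h-\sum_{j\ne i}u_j^h\big)\big|_\ell\in B$.

The tester checks one constraint, chosen uniformly.

A constraint (E1) reads at most $t$ letters. In (E2), each coordinate $\alpha_j$ with $j\neq i$ is constant on $\ell$, so all of $u_j^h|_\ell$ is found in the single letter at $\pi_{\alpha_j}^{-1}h$. Thus (E2) reads at most $t-1$ letters.

For a word $w$ and an $i$-line $\ell\subseteq J_i$, let $x^{i,\ell}\in\mathbb F^{G\times[\Delta]}$ be the word with left views $u_{i,g}|_\ell$. These views lie in $B$. The right view of $x^{i,\ell}$ at $h$ is $u_i^h|_\ell$. If (E1) holds at $h$, then (E2) at $h$ says exactly that these right views lie in $B$. By (U1), the map
$$\mathcal C_t\longrightarrow\prod_{(i,\ell)}T,\qquad w\mapsto(x^{i,\ell})_{(i,\ell)}\tag{5.2}$$
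is therefore an isomorphism.

### 5.2 Rate, Distance and Testability

**Lemma 5.2.** *Let $\sigma=\rho_1+\dots+\rho_{t-1}$. Then $\dim\mathcal C_t\ge(1-4\eta)\sigma LN$, and $\mathcal C_t$ has rate at least $R_t(\delta)-\varepsilon$.*

*Proof.* There are $\sigma L/\Delta$ pairs $(i,\ell)$, so the first claim follows from (5.2) and Theorem 4.1(i). Since $\dim\Sigma_t\le(1+\sigma)L$, the rate is at least $\frac{\sigma}{1+\sigma}-4\eta$. The function $y\mapsto\frac y{1+y}$ is increasing and $1$-Lipschitz for $y\ge0$. By (5.1), the rate is at least $R_t(\delta)-2(t-1)\eta-4\eta\ge R_t(\delta)-\varepsilon$. $\square$

**Lemma 5.3.** *A nonzero $w\in\mathcal C_t$ has more than $\delta N$ nonzero letters. If $t=2$, then $c_h\ne0$ for more than $\delta N$ positions $h$.*

*Proof.* Let $Z=\{h:w_h=0\}$ if $t>2$, and $Z=\{h:c_h=0\}$ if $t=2$. Put $z=|Z|/N$. We must show that $z<\rho$.

By (E1), some $u_{i,g}$ is nonzero. Take the largest $i$ for which this happens, and let $S=\{g:u_{i,g}\ne0\}$. Some $x^{i,\ell}\in T$ is nonzero, so $|S|\ge\gamma^2N/4$ by Theorem 4.1(ii). Also $\rho_i>0$, so $\rho_i\le\rho^i-\eta$.

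Let $g\in S$ and $\alpha\in I$, and put $h=\pi_{\alpha_i}g$. Suppose that
$$h\in Z\qquad\text{and}\qquad\pi_{\alpha_j}^{-1}h\in Z\ \text{ for all }1\le j<i.\tag{5.3}$$
Then all terms of (E1) other than $u_i^h(\alpha)=u_{i,g}(\alpha)$ vanish, so $u_{i,g}(\alpha)=0$.

The coordinates of a uniformly random $\alpha$ are independent. Hence (5.3) has probability $(A\varphi)(g)$, where
$$\varphi=1_Z\cdot(A1_Z)^{i-1}:G\to[0,1].$$
By (U2), we have $A\varphi<\rho_i$ on $S$.

On the other hand, expansion gives $\mathbb E_G|A1_Z-z|\le\lambda$, so $\mathbb E_G\varphi\ge z^i-(i-1)\lambda$. It also gives $\mathbb E_G(A\varphi-\mathbb E_G\varphi)^2\le\lambda^2$. By Cauchy–Schwarz,
$$\mathbb E_S\,A\varphi\ge\mathbb E_G\varphi-\lambda\sqrt{N/|S|}\ge z^i-(t+2/\gamma)\lambda\ge z^i-\eta .$$
The last step uses $\lambda=\gamma^2/32$, $t\le1/\eta$ and $\gamma\le\eta^2$. Thus $z^i<\rho_i+\eta\le\rho^i$. $\square$

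**Lemma 5.4.** *Suppose that $w$ violates a constraint at $h$ for exactly $\beta$ elements $h$. Then changing at most $2tLK_1\beta$ letters turns $w$ into a codeword.*

*Proof.* Each $x^{i,\ell}$ has all left views in $B$ and at most $\beta$ right views outside $B$. Correct each one by Theorem 4.1(iii), and let $w'\in\mathcal C_t$ correspond to the corrected words under (5.2).

By (U1), the $u$-components of $w$ and $w'$ agree outside a set $Y\subseteq G$ with $|Y|\le(t-1)(L/\Delta)K_1\beta$. By (E1), the $c$-components agree at $h$ unless $w$ violates a constraint at $h$ or $h\in\bigcup_b\pi_bY$. So at most $\beta+(1+\Delta)|Y|\le2tLK_1\beta$ letters differ. $\square$

### 5.3 Proof of Theorem 2.2(i)

Rate and distance are given by Lemmas 5.2 and 5.3. There are at most $tLN$ constraints, so a word as in Lemma 5.4 is rejected with probability at least $\beta/(tLN)$. The soundness is therefore at least $1/(2t^2L^2K_1)$. For fixed $t$, both $L$ and $K_1$ are polynomial in $1/\varepsilon$, which gives the bounds on soundness and alphabet dimension. The matrix $H$ does not depend on $G$ and can be found by exhaustive search, so the family is explicit.

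Now let $t=2$. Let $X$ be the simple graph on $G$ whose edges are the pairs $\{g,\pi_bg\}$ with $\pi_bg\ne g$. It has bounded degree and at most $\Delta N$ edges. It has no isolated vertex, since only constant functions are fixed by $A$.

Attach each constraint at $h$ to an edge containing $h$ and any other position it reads. The constraints attached to $e=\{g,h\}$ together take the form $\psi_g(w_g)=\psi_h(w_h)$, for linear maps $\psi_g,\psi_h$ from $\Sigma_2$ to a vector space $\mathcal F(e)$. These maps define a sheaf on $X$ whose $0$-cocycle code is $\mathcal C_2$. A word as in Lemma 5.4 fails on at least $\beta/2$ edges. So the natural tester rejects it with probability at least $\beta/(2\Delta N)\ge\beta/(2LN)$, and the same soundness bound holds. $\square$

## 6 Reaching The Singleton Bound

The components $c_h$ of $\mathcal C_2$ already form a code of relative distance at least $\delta$ and rate close to $1-\delta$. The components $u_{1,g}$ serve only the tester. We now replace them with much shorter certificates.

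### 6.1 Certifying Linear Equations by Pairs

The next lemma recasts the carry vectors and the squaring trick of [ALW].

**Lemma 6.1.** *Let $|\mathbb F|=p^k$ with $p$ prime, let $|I|=L$, and let $U\subseteq\mathbb F^I$ be a subspace. There are a set $\Omega$, a map $\omega:U\to\Omega$, and binary relations $\Phi_{\alpha\alpha'}$ on $\mathbb F\times\Omega$, indexed by $(\alpha,\alpha')\in I^2$, such that:*

*(i) A family $(y_\alpha,\omega_\alpha)_{\alpha\in I}$ satisfies $\Phi_{\alpha\alpha'}\big((y_\alpha,\omega_\alpha),(y_{\alpha'},\omega_{\alpha'})\big)$ for all $\alpha,\alpha'$ if and only if $y\in U$ and $\omega_\alpha=\omega(y)$ for all $\alpha$.*

*(ii) $\log|\Omega|\le kL\log L+L^2\log(3kL^3p^2)$.*

*Proof.* Write $U$ as the kernel of an $\mathbb F_p$-linear map $y\mapsto\sum_\alpha\phi_\alpha(y_\alpha)$ into $\mathbb F_p^{kL}$. Let $\tilde\phi_\alpha(y_\alpha)\in\{0,\dots,p-1\}^{kL}$ be the integer lift of $\phi_\alpha(y_\alpha)$. Then $y\in U$ if and only if $\sum_\alpha\tilde\phi_\alpha(y_\alpha)=p\kappa$ for some $\kappa\in\{0,\dots,L-1\}^{kL}$. Such a $\kappa$ is unique. Put
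$$v_\alpha=L\tilde\phi_\alpha(y_\alpha)-p\kappa\in\mathbb Z^{kL}.$$
This vector depends only on $y_\alpha$ and $\kappa$, and its entries have absolute value at most $Lp$. The equation above is equivalent to $\sum_\alpha v_\alpha=0$.

Let $\Omega$ consist of the pairs $(\kappa,\Gamma)$, where $\kappa\in\{0,\dots,L-1\}^{kL}$ and $\Gamma$ is an integer $I\times I$ matrix whose entries sum to zero and have absolute value at most $kL^3p^2$. Counting gives (ii).

Let $\Phi_{\alpha\alpha'}$ require that $\omega_\alpha=\omega_{\alpha'}$, and that this common value $(\kappa,\Gamma)$ satisfies $\langle v_\alpha,v_{\alpha'}\rangle=\Gamma_{\alpha\alpha'}$.

For $y\in U$, let $\omega(y)$ consist of its vector $\kappa$ and the Gram matrix of the $v_\alpha$. Then $\omega(y)\in\Omega$, and all relations hold. Conversely, if all relations hold, then all $\omega_\alpha$ equal one pair $(\kappa,\Gamma)$, and
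$$\Big\|\sum_\alpha v_\alpha\Big\|^2=\sum_{\alpha,\alpha'}\Gamma_{\alpha\alpha'}=0 .$$
So $y\in U$ and $(\kappa,\Gamma)=\omega(y)$. $\square$

### 6.2 The Construction

Use Section 5 with $t=2$, so that $\eta=\varepsilon/16$ and $L=\Delta^2$. Since $L$ does not depend on the field, we may choose the field now.

Let $p$ be a prime with $L^{L/\eta}\le p\le2L^{L/\eta}$. Given the alphabet $\Sigma$, let $k$ be the largest integer with
$$(1+2\eta)Lk\log p\le\log|\Sigma|.$$
Both $L$ and $\log p$ are polynomial in $1/\varepsilon$. So if the constant $\nu$ in Theorem 2.1 is large enough, then $k\ge16L^4/\eta^2$.

Let $\mathbb F=\mathbb F_{p^k}$, and apply Lemma 6.1 to $U=U_1$. Since $p\ge3L^3$, we have $\log(3kL^3p^2)\le4\sqrt k\log p$. Hence
$$\frac{\log|\Omega|}{\log|\mathbb F|}\le\frac{L\log L}{\log p}+\frac{4L^2}{\sqrt k}\le2\eta .$$
We may therefore identify $(\mathbb F\times\Omega)^I$ with a subset of $\Sigma$. The maximality of $k$ gives
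$$\log|\Sigma|\le(1+2\eta)(1+\tfrac1k)L\log|\mathbb F|\le(1+4\eta)L\log|\mathbb F|.\tag{6.1}$$

**Construction 6.2.** Call a letter $w_h\in\Sigma$ *legal* if it has the form
$$w_h=\big(c_h(\alpha),\omega_h(\alpha)\big)_{\alpha\in I}\in(\mathbb F\times\Omega)^I$$
with $c_h|_\ell\in B$ for all $1$-lines $\ell\subseteq J_1$. Given $w\in\Sigma^G$, the tester acts as follows.

1. Choose $g\in G$ and $\alpha,\alpha'\in I$ uniformly and independently.
2. Read the letters at $h=\pi_{\alpha_1}g$ and $h'=\pi_{\alpha'_1}g$.
3. Accept if both letters are legal and $\Phi_{\alpha\alpha'}\big(w_h(\alpha),w_{h'}(\alpha')\big)$ holds.

Let $\mathcal C\subseteq\Sigma^G$ be the set of words that are always accepted.

### 6.3 Proof of Theorem 2.1

**The Codewords.** For a word with legal letters, define $y_g\in\mathbb F^I$ by $y_g(\alpha)=c_{\pi_{\alpha_1}g}(\alpha)$. By Lemma 6.1, all tests with a given $g$ accept if and only if
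$$y_g\in U_1\qquad\text{and}\qquad\omega_{\pi_{\alpha_1}g}(\alpha)=\omega(y_g)\ \text{ for all }\alpha\in I.\tag{6.2}$$
The map $(g,\alpha)\mapsto(\pi_{\alpha_1}g,\alpha)$ permutes $G\times I$, so (6.2) prescribes each $\omega_h(\alpha)$ exactly once.

For $t=2$, the constraints (E1) say that $u_{1,g}=y_g$, and (E2) is the legality condition on $c_h$. Hence there is a bijection $\mathcal C_2\to\mathcal C$ which keeps the $c_h$, discards the $u_{1,g}$, and adds the certificates prescribed by (6.2).

**Distance and Rate.** Apply Lemma 5.3 to the difference of two words of $\mathcal C_2$. It shows that distinct words of $\mathcal C$ have different $c$-components at more than $\delta N$ positions. By Lemma 5.2, (6.1) and (5.1), the rate of $\mathcal C$ is at least
$$\frac{1-4\eta}{1+4\eta}\,\rho_1\ge\rho_1-8\eta\ge\rho-10\eta\ge1-\delta-\varepsilon .$$

**Soundness.** Let $w\in\Sigma^G$. Call $g$ *bad* if some test with this $g$ rejects, and let $\beta$ be the number of bad elements. The rejection probability is at least $\beta/(L^2N)$.

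If $w_h$ is illegal, then every $\pi_b^{-1}h$ is bad. Put $c_h=0$ for such $h$, so that all $y_g$ are defined. Then (6.2) holds whenever $g$ is not bad.

For each $1$-line $\ell\subseteq J_1$, consider the word in $\mathbb F^{G\times[\Delta]}$ with left views $y_g|_\ell$. Its right views are $c_h|_\ell\in B$, and at most $\beta$ of its left views lie outside $B$. Correct these words by Theorem 4.1(iii); there are at most $\Delta$ of them. By (5.2), the corrected words determine a codeword $(c'_g,u'_{1,g})_{g}$ of $\mathcal C_2$. Let $w'$ be its image in $\mathcal C$.

Let $Y$ consist of the bad elements and of those $g$ at which some left view was changed. Then $|Y|\le(1+\Delta K_1)\beta$. For $g\notin Y$, the words $u'_{1,g}$ and $y_g$ lie in $U_1$ and agree on $J_1$, so they are equal by (U1).

Suppose that $h\notin\bigcup_b\pi_bY$. Then $w_h$ is legal. For every $\alpha$, the element $g=\pi_{\alpha_1}^{-1}h$ lies outside $Y$, and so
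$$w_h(\alpha)=\big(y_g(\alpha),\omega(y_g)\big)=w'_h(\alpha).$$
Thus $w$ and $w'$ differ in at most $\Delta|Y|\le2LK_1\beta$ letters. The soundness is at least $1/(2L^3K_1)$, which is at least $\varepsilon^\nu$ for a large enough absolute constant $\nu$. The family is explicit for the same reason as in §5.3. $\square$

**Corollary 6.3.** *For each of the families $\mathcal C_t$ and $\mathcal C$, there is $\tau>0$ such that $\tau N$ errors can be corrected in $O(N)$ operations, given the graph of §4.2.*

*Proof.* The correction in Theorem 4.1(iii) takes $O(N)$ operations. Indeed, keep a queue of vertices to examine, and after each of the $O(N)$ changes add the neighbors of the changed vertex. Hence the codewords $w'$ in Lemma 5.4 and in §6.3 are computed in linear time.

In either construction, one wrong letter contributes at most $2\Delta$ to $\beta$. So if $\operatorname{dist}(w,w_0)\le\tau$ for a codeword $w_0$, then $\operatorname{dist}(w',w_0)\le(1+4tL\Delta K_1)\tau$. For small $\tau$ this is less than $\delta$, and then $w'=w_0$. $\square$

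# Chapter III. Limitations

## 7 Upper Bounds

Suppose that $C\subseteq\Sigma^n$ has a $t$-query tester of positive soundness, where $t\le n$. A word outside $C$ is rejected on some run, and no codeword agrees with it on the letters read in that run. Therefore
$$C=\{w\in\Sigma^n:\ w|_Q\in C|_Q\text{ for all }Q\subseteq[n]\text{ with }|Q|=t\}.\tag{7.1}$$

### 7.1 Group Codes

**Proposition 7.1.** *Let $C$ be a group code satisfying (7.1), with rate $r$ and minimum distance at least $d\ge2$. Then*
$$\frac{d-1}n\le(1-r)\left(1-\binom{n-d+1}t\Big/\binom nt\right).$$
*For $t=2$, this says that $r\le\frac{n-d+1}{2n-d}\le\frac12$.*

*Proof.* List the $t$-subsets of $[n]$ as $Q_1,Q_2,\dots$. Let $W_j$ be the subgroup of words satisfying the first $j$ conditions in (7.1), and put $e_j=\log[W_{j-1}:W_j]$. Then $\sum_je_j=(1-r)n\log|\Sigma|$.

Let $|S|=d-1$, and let $\Sigma^S$ be the subgroup of words supported on $S$. It meets $C$ trivially. The index $[\Sigma^S\cap W_{j-1}:\Sigma^S\cap W_j]$ is at most $[W_{j-1}:W_j]$, and it equals $1$ if $Q_j\cap S=\emptyset$. Hence
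$$(d-1)\log|\Sigma|\le\sum_{j:\,Q_j\cap S\ne\emptyset}e_j .$$
Average over $S$, noting that a random $S$ misses $Q_j$ with probability $\binom{n-d+1}t/\binom nt$. For $t=2$, the complementary probability is $\frac{(d-1)(2n-d)}{n(n-1)}$. $\square$

*Proof of Theorem 2.2(ii).* For large $n$, apply Proposition 7.1 with $d=\lceil\delta n\rceil$. The ratio of binomial coefficients is $(1-\delta)^t+O_t(1/n)$, and the bound follows. $\square$

### 7.2 Proof of Theorem 2.3

**Proof of (i).** We use the random ordering argument of Paturi, Pudlák and Zane [PPZ]; see also [FM]. Put $q=|\Sigma|$ and $m=n-d+1$.

Order the positions as $v_1,\dots,v_n$. For $c\in C$, let $N_i(c)$ count the letters $a$ such that $(c_{v_j},a)\in C|_{\{v_j,v_i\}}$ for all $j<i$. Choose letters for $v_1,\dots,v_m$ in turn, each uniformly among those compatible in this sense with the earlier ones, and stop if there is none. This produces the first $m$ letters of $c$ with probability $\prod_{i\le m}N_i(c)^{-1}$. These letters determine $c$, so the probabilities sum to at most $1$. Jensen's inequality gives
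$$\log|C|\le\mathbb E_{c\in C}\sum_{i\le m}\log N_i(c).$$

Now choose the order uniformly at random, and condition on $c$ and $v_i=v$. Since $d\ge2$, (7.1) shows that each letter $a\ne c_v$ is incompatible with $c_u$ for some $u\ne v$. This $u$ precedes $v$ with probability $\frac{i-1}{n-1}$. Hence
$$\mathbb E\,N_i(c)\le q-(q-1)\tfrac{i-1}{n-1}\le q\big(1-\tfrac{i-1}{2n}\big).$$
A second use of Jensen's inequality yields $\log|C|\le m\log q-\frac{m(m-1)}{4n}$, which implies (i).

**Proof of (ii).** Changing one letter of a codeword gives a word at distance $1/n$ from $C$. So every position is read with probability at least $\mu/n$, and therefore $\mu\le2$.

For $u\ne v$, let $p_{uv}$ be the probability that both $u$ and $v$ are read, and put $p_{vv}=0$. Form a set $S$ by including each position independently with probability $\mu/4$. Obtain $S'$ from $S$ by deleting every $v$ with $\sum_{u\in S}p_{uv}\ge\mu/n$. Since $\sum_{u,v}p_{uv}\le2$, the expected number of deletions is at most $\frac n\mu\cdot2(\mu/4)^2=\mu n/8$. So for some outcome $|S'|\ge\mu n/8$.

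Suppose that two codewords $c,c'$ agree outside $S'$ and differ at some $v\in S'$. Let $w$ be $c$ with its letter at $v$ replaced by $c'_v$. Unless the tester reads $v$ and another position of $S'$, what it sees agrees with $c$ or with $c'$. So it rejects $w$ with probability less than $\mu/n$, although $\operatorname{dist}(w,C)=1/n$. This contradiction shows that codewords are determined by their letters outside $S'$. Hence $r\le1-\mu/8$. $\square$
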